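\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\id{\operatorname{id}}
\def\ch{\operatorname{ch}}
\def\sign{\operatorname{sign}}
\def\Th{\operatorname{Th}}
\def\Diff{\operatorname{Diff}}
\def\num{\operatorname{num}}
\let\eps=\varepsilon
\let\phy=\varphi
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem*{thm}{Theorem}

\begin{document}

\title{Closed geodesics on Milnor spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that an exotic sphere of dimension~$4k-1$ that bounds a parallelisable manifold carries no Riemannian metric all of whose geodesics are closed. As an application, every closed simply connected manifold of dimension~$7$ or~$11$ with such a metric is diffeomorphic to the standard sphere.
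\end{abstract}
\maketitle

A Riemannian metric on a closed manifold is called a {\em Besse metric\/} if all its geodesics are closed. The compact rank one symmetric spaces are the only simply connected manifolds that are known to carry one. By theorems of Wadsley, Bott, Samelson and McCleary, every simply connected Besse manifold has the integral cohomology ring of such a space, see~\cite[Chapter~7]{Be} and the introduction of~\cite{RW}. In odd dimensions, it is therefore a homotopy sphere.

The question whether other diffeomorphism types occur goes back to Besse's book~\cite{Be}; see~\cite{COS} for a recent discussion. It is known that a Blaschke metric on a homotopy sphere is round. On the other hand, B\'erard-Bergery found an exotic $10$-sphere on which all geodesics through one point are simple, closed and of equal length~\cite{BB}. Tang and Zhang used $\eta$-invariants to show that all Eells-Kuiper quaternionic planes have metrics of this kind~\cite{TZ}. For general Besse metrics on homotopy spheres of dimension at least four, Radeschi and Wilking proved that all prime geodesics have the same length~\cite{RW}. None of these results excludes a Besse metric on an exotic sphere, for example on one of Milnor's $7$-spheres.

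In this article, we exclude all exotic spheres in the Kervaire-Milnor groups~$bP_{4k}$. This answers the question completely in the first dimension where exotic spheres are known to exist.

\begin{thm}[see Theorem~\ref{MainTheorem} and Corollary~\ref{MainCor} below]
Let~$k\ge2$.
\begin{enumerate}
\item If a homotopy sphere of dimension~$4k-1$ bounds a parallelisable manifold and carries a Besse metric, then it is diffeomorphic to~$S^{4k-1}$.
\item Every closed simply connected Besse manifold of dimension~$7$ or~$11$ is diffeomorphic to the standard sphere.
\end{enumerate}
\end{thm}

The geodesics are allowed to have self-intersections. We make no claim about the Kervaire spheres, or about homotopy spheres that do not bound parallelisable manifolds.

The idea is to evaluate the two ingredients of the Eells-Kuiper invariant~\cite{EK} of a Besse sphere~$\Sigma$ by means of the double fibration $\Sigma\leftarrow S\to Q$, where~$S$ is the unit tangent bundle and~$Q$ is the manifold of geodesics. For a stable framing~$\tau$ of~$\Sigma$, the linearised geodesic flow defines a number~$q(\tau)\in\frac12\Z$. We show that the signature defect of~$\tau$ is an explicit multiple of~$q(\tau)$. Here we use the duality for difference functions of generating families, which is due to Fuchs and Rutherford~\cite{FR} and Sabloff and Traynor~\cite{ST}, see also~\cite{EES}. Framings induced by generating families also occur in the work of \'Alvarez-Gavela~\cite{AG} on Lagrangian homotopy spheres. Like Abouzaid's earlier theorem~\cite{Ab}, that work concerns homotopy spheres modulo~$bP$.

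We also show that the Dirac part of the invariant gives a divisibility property of~$q(\tau)$ if~$\tau$ bounds. For this, we compare the first two critical levels of the energy on the free loop space with those of the round sphere. The comparison produces a class in the equivariant $KO$-theory of~$S$ that we do not determine, and that could contribute an error of order two. We remove this error with the Adams operation~$\psi^3$ and the reversibility of the geodesic flow.

Section~\ref{LoopSection} contains the Morse theory of the loop spaces. The divisibility property is proved in section~\ref{KSection}. In section~\ref{SignSection}, we compute the signature defect and deduce the theorem.

\section{Loop spaces of Besse spheres}\label{LoopSection}

Throughout, $k\ge2$, $n=4k-1$, and~$\Sigma$ is an oriented homotopy $n$-sphere with a Besse metric. By~\cite{RW}, we may assume that all prime geodesics have length~$1$. Objects that belong to the round sphere~$S^n$ with geodesics of length~$1$ get an additional subscript~$0$. Framings are always stable.

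\subsection{Negative bundles}
Let~$\pi\colon S\to\Sigma$ be the unit tangent bundle, with fibres~$S_p$, and fix a section~$\sigma\colon\Sigma\to S$. For~$v\in S$, let~$c_v$ be the geodesic with initial velocity~$v$, and put~$\nu_v=v^\perp$. The geodesic flow is an action of~$T=\R/\Z$ on~$S$. Together with the {\em reversal\/}~$v\mapsto-v$, it generates a free action of~$G=O(2)$. We put~$Q=S/T$.

Let~$S_m$ denote~$S$ with the action of~$G$ through~$G/\Z_m\cong G$. The standard character~$t$ of~$T$ defines a line bundle~$L\to Q$, which pulls back to~$t^m$ on~$S_m$. We write $u=c_1(t)$ and~$\omega=c_1(L)$.

The energy~$E(c)=\int_0^1|c'|^2$ is a $G$-invariant Morse-Bott function on the free loop space~$\Lambda$ of~$\Sigma$, see~\cite{RW}. Its critical manifolds are~$\Sigma$ and the manifolds~$S_m$, which have energy~$m^2$. Let~$N_m\to S_m$ be the negative bundle, and put~$N=N_1$. The action of~$\Z_2\subset T$ gives a splitting~$N_2=N\oplus N^-$.

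The normal Jacobi fields along~$c_v$ are $1$-periodic and form a symplectic vector space~$\mathcal J_v$. The bundle~$\mathcal J$ is the pullback of~$TQ$. The fields with~$X(0)=0$ form a Lagrangian subbundle~$\mathcal J^D$, which we identify with~$\nu$ by~$X\mapsto X'(0)$.

\begin{Lemma}\label{IndexLemma}
The bundle~$N_m$ has rank~$(2m-1)(n-1)$. There is a $T$-invariant splitting~$\mathcal J_\C=P\oplus\bar P$ and a $T$-equivariant isomorphism
\begin{equation}\label{NminusFormula}
N^-_\C\cong t\otimes(N_\C\oplus P)
\end{equation}
over~$S_2$. The projection~$\Phi'\colon\nu_\C=\mathcal J^D_\C\to P$ is an isomorphism. There is a nonequivariant isomorphism~$\Phi\colon N\oplus\nu\to N^-$ whose complexification is homotopic to~$\id\oplus\Phi'$ under~\eqref{NminusFormula}.
\end{Lemma}

\begin{proof}
Following Bott~\cite{Bo}, we consider the index form on complex normal fields along~$c_v$ with~$X(s+1)=e^{2\pi i\theta}X(s)$. In terms of the periodic field~$Y=e^{-2\pi i\theta s}X$, it reads
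$$I_\theta(Y)=\int_0^1|Y'+2\pi i\theta Y|^2-\langle R(Y,c_v')c_v',Y\rangle\,ds\;.$$
For~$0<\theta<1$, this form is nondegenerate, so its negative eigenspaces form a $T$-equivariant bundle~$N^\theta$. The kernel of~$I_0$ is~$\mathcal J_\C$. On this kernel, $\frac\partial{\partial\theta}I_\theta|_{\theta=0}$ is a nonzero multiple of the Hermitian form associated to the symplectic form. Let~$P$ be its negative eigenspace. Then~$\bar P$ is the positive eigenspace, and~$N^\theta\to N_\C\oplus P$ as~$\theta\to0$. Since~$N^-_\C=t\otimes N^{1/2}$, we obtain~\eqref{NminusFormula}. The isotropic space~$\mathcal J^D_\C$ meets~$\bar P$ trivially, so~$\Phi'$ is an isomorphism.

Let~$N^D$ be the negative eigenspace for the boundary condition $X(0)=X(1)=0$. Every periodic field satisfies this condition after subtracting a Jacobi field, so~$N^D$ projects isomorphically to~$N$. The fields~$X\in(N^D\oplus\mathcal J^D)_\C$ are admissible for all~$\theta$, and the index form is negative semidefinite on them. Hence this space projects injectively, and thus isomorphically, to~$N^\theta$. For~$\theta=\frac12$, this defines~$\Phi$. For~$\theta\to0$, we get a triangular map with diagonal~$\id\oplus\Phi'$.

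Let~$\lambda$ be the rank of~$N$. The complexification of~$N_m$ is the sum of~$N_\C$ and the bundles~$N^{j/m}$ for~$0<j<m$, so its rank is~$\lambda+(m-1)(\lambda+n-1)$. Therefore, the first nonzero homology group of~$(\Lambda,\Sigma)$ lies in degree~$\lambda$. As~$\Sigma\simeq S^n$, we have~$\lambda=n-1$.
\end{proof}

\subsection{Paths with fixed endpoints}
Fix~$r_0>0$ such that~$2r_0$ is smaller than the injectivity radius, and put~$e_0=(1-2r_0)^2$. Let~$\Lambda^0=\Sigma$ and $\Lambda^m=\{E\le(m+r_0)^2\}$ for~$m\ge1$. Let~$\Omega^m_p\subset\Omega_p$ denote the loops in~$\Lambda^m\subset\Lambda$ that start at~$p$.

For~$e\le1$, let~$F_{p,p'}(e)$ be the space of broken geodesics from~$p$ to~$p'$ of energy at most~$e$, with a fixed large number of break points. We write~$l$ for its dimension, and~$r$ for the distance from~$p$ to~$p'$.

\begin{Lemma}\label{PathLemma}
\begin{enumerate}
\item For~$r\le r_0$, the value~$e_0$ is regular, and~$F_{p,p'}(e_0)$ is a disc.
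\item For~$0<r\le r_0$, exactly one geodesic from~$p$ to~$p'$ has energy in~$[e_0,1]$. It has length~$1-r$ and is nondegenerate of index~$n-1$.
\item For~$p\ne p'$, the value~$1$ is regular, and~$F_{p,p'}(1)\simeq S^{n-1}$.
\item The quotient~$\Omega^m_p/\Omega^{m-1}_p$ is homotopy equivalent to the Thom space of~$N_m|_{S_p}$, as a family over~$\Sigma$.
\end{enumerate}
\end{Lemma}

We call the geodesic in~(2) the {\em long geodesic.}

\begin{proof}
A geodesic of length~$s\le1$ from~$p$ to~$p'$ continues as a geodesic of length~$1-s$ from~$p'$ to~$p$. This proves the regularity of~$e_0$ and~$1$. It also proves~(2), because Jacobi fields are periodic and~$N^D$ has rank~$n-1$.

For the same reason, the only geodesic loops at~$p$ with length in $[m-2r_0,m+2r_0]$ are the closed geodesics of length~$m$. They form a nondegenerate critical manifold~$S_p$ with negative bundle~$N_m$. In particular, the sets~$\{E\le(m\pm r_0)^2\}\subset\Lambda$ fibre over~$\Sigma$, up to homotopy. The inclusion of~$\Lambda^{m-1}$ in~$\{E\le(m-r_0)^2\}$ is a homotopy equivalence, so the same holds for the fibres. This gives~(4).

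For~$m=1$, we see that~$F_{p,p}(e_0)$ is contractible. Its boundary is simply connected because it is built from handles of index much smaller than~$l$. Hence it is a disc, and~(1) follows. For small~$r$, claim~(3) follows from~(1) and~(2), and the spaces~$F_{p,p'}(1)$ form a bundle over~$\{p\ne p'\}$.
\end{proof}

We fix~$p\in\Sigma$ and map~$Z=T\times S_p$ to~$S$ by the geodesic flow. By~(3), the degree of~$Z\to\Sigma$ is~$\pm\chi(S^{n-1})=\pm2$. Let~$y\in H^{n-1}(Q)$ be the fibre integral of the pullback of the orientation class of~$\Sigma$. It is Poincar\'e dual to~$S_p\to Q$.

\begin{Lemma}\label{QLemma}
The manifold~$Q$ is spin, and its integral cohomology is torsion free and concentrated in even degrees. A rational basis is given by $1,\omega,\dots,\omega^{n-1}$ and~$y$. For a suitable orientation,
$$\omega y=0\;,\qquad\int_Q\omega^{n-1}=2\;,\qquad\int_Qy^2=-2\;,\qquad\text{and}\qquad y\equiv\omega^{2k-1}\mod2\;.$$
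\end{Lemma}

\begin{proof}
The cohomology of~$S$ is that of~$S^n\times S^{n-1}$. The Gysin sequence and Poincar\'e duality give the additive statements. They also show that~$\omega y=0$ and that~$\omega^{2k-1}$ is primitive in~$H^{n-1}(Q)\cong\Z^2$. As~$N^-$ is real, \eqref{NminusFormula} gives~$c_1(P)=-(n-1)\,\omega$, so~$Q$ is spin. Since~$n-1\equiv2$ mod~$4$, the middle Wu class vanishes. Thus the intersection form is even and unimodular of rank~$2$, hence hyperbolic. Finally, $\int y^2=\pm\langle y,[S_p]\rangle$ is the degree of~$Z\to\Sigma$ up to sign, and~$\omega^{2k-1}$ generates~$y^\perp$.
\end{proof}

\subsection{Comparison with the round sphere}
Let~$h\colon\Sigma\to S^n$ be a smooth map of degree one. Equivariant Morse theory allows us to replace~$\Lambda^m$ by~$\Sigma\cup D(N_1)\cup\dots\cup D(N_m)$, and similarly for~$\Lambda_0^m$.

\begin{Proposition}\label{CompareProp}
The map~$\Lambda h\colon\Lambda^2\to\Lambda_0$ is $G$-homotopic relative to~$\Sigma$ to a map~$g$ with~$g(\Lambda^m)\subset\Lambda^m_0$ for~$m=1$,~$2$.
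\end{Proposition}

\begin{proof}
We pull back the orientation class of~$\Sigma$ to~$\Lambda\times ET$ and integrate over~$T$. The resulting class vanishes on the constant loops and lifts uniquely to a class~$y\in H^{n-1}_T(\Lambda,\Sigma;\Q)$. Put~$d_m=(2m+1)(n-1)$ and
$$z_m=y\,\prod_{j=1}^m\bigl(y^2+j^{n+1}u^{n-1}\bigr)\quad\in H_T^{d_m}(\Lambda,\Sigma;\Q)\;.$$
These classes are preserved by~$\Lambda h$. On~$S_j$, the classes~$y$ and~$u$ restrict to~$jy$ and~$\omega/j$, so the $j$-th factor vanishes there by Lemma~\ref{QLemma}. By induction, $z_m$ vanishes on~$(\Lambda^m,\Sigma)$. It restricts to~$y^{2m+1}\ne0$ on~$\Omega_p$. Hence~$z_m$ is the image of a nonzero multiple of the Thom class of~$N_{m+1}$, which spans~$H_T^{d_m}(\Lambda,\Lambda^m;\Q)$. The reversal changes the signs of~$y$ and~$u$. So it reverses the orientation of every~$N_m$ and preserves that of~$Q$.

The pair~$(\Lambda_0,\Lambda_0^m)$ is $(d_m-1)$-connected, and its next homotopy group is~$\Z$, with the reversal acting by~$-1$. For~$m=1$, put~$A=\Sigma$. For~$m=2$, let~$A$ be the union of~$\Lambda^1$ and the $\Z_2$-fixed set of~$\Lambda^2$. This fixed set consists of doubled loops and is another copy of~$\Lambda^1$, which meets the first one in~$\Sigma$. So once the case~$m=1$ is settled, the required homotopy is given on~$A$.

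In both cases, $G$ acts freely on~$\Lambda^m\setminus A$. The quotient is a connected manifold of dimension~$d_m$, and its orientation character is the one by which~$G$ acts on the coefficient group. Hence there is a single obstruction, which is an integer. It is detected by the pullback of the Thom class of~$N_{m+1,0}$ to~$H_T^{d_m}(\Lambda^m,A;\Q)$. This group injects into~$H_T^{d_m}(\Lambda^m,\Sigma;\Q)$, because~$H^*_T(A,\Sigma;\Q)$ vanishes in odd degrees. There, the pullback is a multiple of~$z_m$, so it is zero.
\end{proof}

For the round sphere, $N_0=\nu_0$, and~$N_0^-$ is the tensor product of~$\nu_0$ with the standard representation of~$G$. The bundle~$\nu_0$ is the complement in~$\R^{n+1}$ of the plane of the great circle, and this plane bundle is given by a representation of~$G$. Thus~$N_{m,0}$ is stably isomorphic to a virtual representation~$V_m$. The characters on~$T$ are
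\begin{equation}\label{RoundFormula}
V_1=n+1-L-L^{-1}\qquad\text{and}\qquad V_2-V_1=n\,(t+t^{-1})-t^3-t^{-3}\;.
\end{equation}
Nonequivariantly, these isomorphisms come from the standard framing~$\tau_0$ of~$S^n$.

The map~$g$ induces $G$-maps~$\Th(N_m)\to\Th(N_{m,0})$ for~$m=1$,~$2$. They have degree~$\pm1$ on the bottom cells, since the bottom class comes from the homology of~$\Lambda$ and~$\Lambda h$ is a homotopy equivalence. We obtain stable $G$-maps
$$\zeta_m\colon\Th(N_m)\to S^{V_m}$$
of degree~$\pm1$ on each fibre. As~$G$ acts freely on~$S_1$, we may invert~$\zeta_1$ as a stable fibre homotopy equivalence over~$S/G$. We put
\begin{equation}\label{XiDef}
\xi_1=N-V_1\;,\qquad\xi^-=N^--(V_2-V_1)\;,\qquad\text{and}\qquad\xi=\xi^--\xi_1\;.
\end{equation}
Then~$\xi=(N_2-V_2)-2(N-V_1)$ is a virtual $G$-bundle on~$S_2$. The product~$\zeta=\zeta_2\wedge\zeta_1^{-2}$ is a stable $G$-map from its Thom space to~$S^0$, of degree~$\pm1$ on each fibre.

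\subsection{Products of loops}
By Lemma~\ref{IndexLemma}, $\Phi$ identifies~$\sigma^*\xi$ stably with~$T\Sigma$. So a framing~$\tau$ of~$\Sigma$ gives a framing of~$\sigma^*\xi$. We write~$J\tau$ for the underlying fibre homotopy trivialisation.

\begin{Proposition}\label{ProductProp}
If~$(\Sigma,\tau)$ is a framed boundary, then~$\sigma^*\zeta$ is homotopic to~$\pm J\tau$.
\end{Proposition}

\begin{proof}
All maps in this proof are nonequivariant families of stable maps, parametrised by~$p\in\Sigma$. We write~$v=\sigma(p)$ and ignore global signs. Let~$\alpha\colon S^{N_v}\to\Omega^1_p$ be the inclusion of the fibre of the Thom space in Lemma~\ref{PathLemma}~(4).

For~$w\in S_p$, put~$p_w=\exp_p(-r_0w)$. Let~$\beta(w)$ be the loop that follows the short geodesic from~$p$ to~$p_v$, then runs to~$p_w$ in the contractible space~$\Sigma\setminus\{p\}$, and returns on the short geodesic. This defines $\beta\colon S^{\nu_v}=S_p\to\Omega_p$. The adjoint~$S^{T_p\Sigma}\to\Sigma$ of~$\beta$ is inverse to the collapse onto a ball around~$p$. By the Pontryagin-Thom construction, the framed fundamental class~$S^n\to\Sigma_+$ followed by this collapse is~$(J\tau)^{-1}$. As~$\tau$ bounds, this class lies in the reduced summand of~$\Sigma_+$, where it is inverse to~$h$. Therefore, the adjoint of~$h\beta$ is~$J\tau$.

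We compute two Pontryagin products. The bundle of the spaces~$F_{p,p'}(1)$ is trivial over~$p'\in\Sigma\setminus\{p\}$. If we append the short geodesic from~$p_w$ to~$p$ to the paths in~$F_{p,p_w}(1)$, then the long geodesic becomes~$c_w$, and its negative disc becomes~$D(N_w)$. We obtain a map $F_{p,p_v}(1)\times S_p\to\Omega_p^1$ that parametrises the Thom space fibre by fibre, and that represents the product of~$\alpha$ and~$\beta$. Hence~$\alpha\beta$ factors through~$\Omega^1_p$, and its composition with the collapse~$\Omega^1_p\to S^{N_v\oplus\nu_v}$ onto a neighbourhood of~$c_v$ is the identity.

Now concatenate the loops in~$D(N_v)$ with those in~$D(N)|_{S_p}$. This family has energy at most~$4$, and the only critical point of energy~$4$ in it is the double of~$c_v$. The tangent space of the family at this point consists of~$N^D$ on the first half and of~$N^D\oplus\mathcal J^D$ on the second half. Up to a constant linear combination of the two copies of~$N^D$, its projection to~$N_2$ is~$\id\oplus\Phi$. Therefore,
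\begin{equation}\label{TripleFormula}
\alpha\alpha\beta\colon S^{N_v\oplus N_v\oplus\nu_v}\to\Omega_p/\Omega_p^1
\end{equation}
is~$\id\oplus\Phi$, followed by the inclusion of the fibre of~$\Th(N_2)$ at~$v$. In this range of dimensions, we need not distinguish~$\Omega_p^2$ from~$\Omega_p$.

By homotopy lifting, we may assume that~$g$ and its homotopy to~$\Lambda h$ cover~$h$. A section~$\sigma_0$ of~$h^*S_0$, where~$S_0$ is the unit tangent bundle of~$S^n$, gives families~$\alpha_0$, $\beta_0$ in the loop spaces of~$S^n$. Stably, $\Omega S^n$ is a wedge of spheres~$\iota^j$ of dimension~$j(n-1)$. So its reduced stable homotopy group in degree~$2n-1$ is $\pi_n^s\,\iota\oplus\Z_2\,\eta\iota^2$, where~$\eta$ is the Hopf map. Hence there are stable fibre homotopy equivalences~$f$, $f'$ and numbers~$o$, $o'\in\Z_2$ with
$$h\alpha=\alpha_0f+o\,\eta\iota^2\qquad\text{and}\qquad h\beta=\beta_0f'+o'\,\eta\iota^2\;,$$
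where the last terms are supported on the top cell of~$\Sigma$.

As~$w$ runs through~$S_p$, the fibres~$S^{N_w}$ sweep out the cell~$\iota^2$ once. So we can achieve~$o=0$ by changing~$\sigma_0$ by~$\eta\in\pi_n(S^{n-1})$ if necessary. Both~$h(\alpha\beta)$ and~$\alpha_0\beta_0$ vanish in the fibrewise quotient~$\Omega_0/\Omega^1_0$. This quotient is $(3n-4)$-connected, so the class~$\eta\iota^3$ on the top cell of~$\Sigma$ is nonzero there. Thus~$o'=0$ as well.

We now apply~\eqref{TripleFormula} to both spheres. For the round one, $\Phi$ is given by a constant matrix on~$\nu_0\oplus\nu_0$. We get
$$\zeta_1=J\tau_0\circ f\qquad\text{and}\qquad\zeta_2\circ(\id\oplus\Phi)=(J\tau_0\circ f)^{\wedge2}\wedge(J\tau_0\circ f')$$
over~$\sigma$. Taking adjoints in~$h\beta=\beta_0f'$ gives~$J\tau=J\tau_0\circ f'$, and the claim follows.
\end{proof}

\section{A secondary Chern character}\label{KSection}

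In this section, we define~$q(\tau)$ and prove its divisibility property. We put~$a_k=1$ for even~$k$ and~$a_k=2$ for odd~$k$. We also put~$b_k=B_{2k}/4k$, where~$B_2=\frac16$, $B_4=-\frac1{30}$, \dots\ are the Bernoulli numbers. The Chern character of a real bundle is that of its complexification.

\subsection{Framed equivariant bundles}
Let~$A\to S$ be a map from a finite complex, and let~$X_A=S_2\cup(T\times CA)$, where~$CA$ is the cone. By Lemma~\ref{QLemma},
$$H_T^{4k}(X_A;\Q)=\Q\,u^{2k}\oplus H^n(A;\Q)\;.$$
A virtual $T$-bundle~$\gamma$ on~$S_2$ with a framing~$\phy$ over~$A$ extends to~$X_A$. We write~$q(\gamma,\phy)\in H^n(A;\Q)$ for the second component of the class~$\ch_{2k}$ of this extension. It is additive in~$(\gamma,\phy)$ and natural in~$A$, and it vanishes for representations with their constant framing.

If~$A$ is a closed oriented $n$-manifold, we get a number~$q(\gamma,\phy;A)$. A change of~$\phy$ by a class~$\kappa\in K^{-1}(A)$ changes it by~$\langle\ch\kappa,[A]\rangle$. If~$\kappa$ is real and~$A$ is spin with trivial rational Pontryagin classes, then this change lies in~$a_k\Z$, by the integrality theorem of~\cite{AH} for~$A\times S^1$.

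\begin{Lemma}\label{InvariantLemma}
Let~$A\to S$ be a $T$-map from a closed $n$-manifold, and let~$\phy$ be $T$-invariant. If~$\ch_{2k}(\gamma)=0$, or if~$A=Z$, then~$q(\gamma,\phy)=0$.
\end{Lemma}

\begin{proof}
The extension is pulled back from the $T$-space~$S_2\cup CA$. So its class~$\ch_{2k}$ comes from $H^{4k}(Q,A/T;\Q)\cong H^{4k}(Q;\Q)$, which settles the first case. For~$A=Z$, the class~$\omega$ lifts to~$\omega'\in H^2(Q,S_p;\Q)$, and~$\omega'^{2k}$ spans this group. On~$X_Z$, the difference~$\omega'-2u$ comes from~$H_T^2(X_Z,S_2)$. Its square and its product with~$u$ vanish, so~$\omega'^{2k}=(2u)^{2k}$.
\end{proof}

A framing~$\tau$ of~$\Sigma$ gives a framing of~$P$ over all of~$S$ by means of~$\Phi'$. We define
$$q(\tau)=q(P,\tau;\sigma)\;.$$
Let~$\Psi\in K^{-1}(Z)$ be the linearised geodesic flow, written in the framing~$\tau$ as a map from~$T\times S_p$ to the stable symplectic group. Let~$\ch\Psi\in\Z$ be the integral of its Chern character over~$Z$.

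\begin{Lemma}\label{PsiLemma}
We have~$2q(\tau)=\pm\ch\Psi$ and~$q(\xi,\tau;\sigma)=q(\tau)$.
\end{Lemma}

\begin{proof}
Over~$Z$, the framing~$\tau$ of~$P$ differs from a $T$-invariant one by~$\Psi$, up to inversion or complex conjugation. As~$Z\to\Sigma$ has degree~$\pm2$, the first claim follows from Lemma~\ref{InvariantLemma}.

The bundle~$t\otimes(N_\C\oplus P)$ is real, so its Chern character does not involve~$y$. On~$X_\sigma$, the classes~$\ch_j(N_\C\oplus P)$ for~$j<2k$ are therefore multiples of~$u^j$. Hence the factor~$t$ in~\eqref{NminusFormula} does not affect~$q$. The second claim now follows from~\eqref{XiDef} and the last statement of Lemma~\ref{IndexLemma}.
\end{proof}

\subsection{Real bundles on the manifold of geodesics}
Put~$x=L+L^{-1}-2$. The ring~$\mathcal R=\Z[x]/(x^{2k})$ is a subring of the torsion free ring~$K(Q)$, and we identify elements of~$K(Q)$ with their Chern characters. Evaluation at~$x=-4$, that is, at~$L=-1$, is a ring homomorphism~$\mathcal R\to\Z/4^{2k}$. It is invariant under the Adams operation~$\psi^3$, because~$\psi^3x=x\,(x+3)^2$.

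\begin{Lemma}\label{RealLemma}
\begin{enumerate}
\item A class~$z\in H^{4*}(Q;\Q)$ lies in~$\mathcal R$ if~$\int_Qz\,x^j\,\hat A(Q)\in2\Z$ for all~$j\ge0$. In particular, the complexification of~$KO(Q)$ lies in~$\mathcal R$.
\item If~$d\in KO(Q)$ has rank zero and~$\hat A(d)\in\mathcal R$, then~$d(-4)\equiv0$ mod~$4^{2k}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The spin manifold~$Q$ has dimension~$8k-4$, so~$\int\ch(d)\,\hat A(Q)$ is even for every real bundle~$d$ by~\cite{AH}. In particular, all numbers~$\int x^j\hat A(Q)$ are even, and the one for~$j=2k-1$ equals~$2$. By Lemma~\ref{QLemma}, $z$ is a rational polynomial in~$x$. Its coefficients are integers by induction, which proves~(1).

For~(2), write~$d=\sum c_j\,(L^j+L^{-j}-2)$, and let~$c$ be the sum of the~$c_j$ with~$j$ odd. Then~$d(-4)=-4c$, and
$$\hat A(d)=\psi^3\hat A(d)\cdot\prod_j\Bigl(\frac{1+L^j+L^{-j}}3\Bigr)^{c_j}\;.$$
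As~$\hat A(d)$ is a unit of~$\mathcal R$, evaluation gives~$(-3)^c\equiv1$ mod~$2^{4k}$. The order of~$-3$ modulo~$2^{4k}$ is~$2^{4k-2}$, so~$2^{4k-2}$ divides~$c$.
\end{proof}

Write~$\xi$ as the difference of a $G$-bundle and a representation~$V$. We may assume that~$V$ is spin, of dimension divisible by~$8$. Because of~$\zeta$, the $G$-bundle has the same equivariant Stiefel-Whitney classes as~$V$, so it has an equivariant spin structure. The pullback by~$\zeta$ of the $KO_G$-Thom class of~$V$ is a multiple of the Thom class of this bundle. Up to sign, the factor is a class~$w\in KO_G(S_2)$ with
\begin{equation}\label{ChwFormula}
\ch w=\hat A(\xi)\quad\in H_T^*(S_2;\Q)\;.
\end{equation}
We split~$w=w^++w^-$ according to the action of~$\Z_2\subset T$. The classes~$w^+$ and~$(t+t^{-1})\,w^-$ are real and descend to~$Q$, so their complexifications lie in~$\mathcal R$. Note that~$(t+t^{-1})^2=x+4$ is not a zero divisor in~$K_T(S_2)=K(Q)\oplus t\,K(Q)$.

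\begin{Lemma}\label{OddLemma}
There is a polynomial~$f\in\Z[x]$ such that the Chern character of $w^--(t+t^{-1})\,f(x)$ is concentrated in degree~$8k-4$.
\end{Lemma}

\begin{proof}
We work with complexifications. The same construction for~$\zeta_1$ shows that~$\hat A(\xi_1)\in\mathcal R$. Equation~\eqref{NminusFormula} and its conjugate give $(t+t^{-1})\,N^-=2N+TQ$. For the round sphere, this and~\eqref{RoundFormula} express~$TQ_0$ as the polynomial
$$T_0=4k\,(L+L^{-1})-L^2-L^{-2}-2\;.$$
We use the same polynomial on~$Q$ and put~$d=TQ-T_0$. Then
\begin{equation}\label{XiminusFormula}
(t+t^{-1})\,\xi^-=2\xi_1+d\;.
\end{equation}
The numbers $\int_Qx^j\hat A(T_0)=\int_{Q_0}x^j\hat A(Q_0)$ are even, so~$\hat A(d)^{-1}\in\mathcal R$ by Lemma~\ref{RealLemma}~(1). By Lemma~\ref{RealLemma}~(2), both~$\xi_1$ and~$d$ are divisible by~$x+4$ in~$\mathcal R$. Hence~\eqref{XiminusFormula} implies~$\xi^-\in(t+t^{-1})\,\mathcal R$.

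We can therefore write~$\xi=\sum c_j\,(t^j+t^{-j}-2)$. The sum of the~$c_j$ with~$j$ odd is zero, because~$\xi^-$ has rank zero. The sum of those with~$j\equiv2$ mod~$4$ is even, because~$\xi_1(-4)\equiv0$. We apply~$\psi^3$ to the definition of~$w$. It multiplies a spin Thom class by Bott's class~$\rho^3$, which depends only on the complexified bundle, cf.~\cite{A}. After localisation at~$2$, we obtain
$$w=\rho\cdot\psi^3w\qquad\text{with}\qquad\rho=\prod_j\Bigl(\frac{1+t^j+t^{-j}}3\Bigr)^{c_j}=\rho_0(x)+(t+t^{-1})\,\rho_1(x)\;.$$
Putting~$t=i$, we see that~$\rho_0(-4)\equiv1$ mod~$8$.

Let~$b=(t+t^{-1})\,w^-\in\mathcal R$. We multiply the odd part of the equation above by $t^3+t^{-3}=(t+t^{-1})(x+1)$ and get
$$(x+1)\,b=\rho_0\,\psi^3b+(x+4)(x+1)\,\rho_1\,\psi^3w^+\;.$$
At~$x=-4$, this says that~$(3+\rho_0(-4))\,b(-4)\equiv0$ mod~$4^{2k}$. So~$4^{2k-1}$ divides~$b(-4)$, and~$b=(x+4)\,f(x)+c\,x^{2k-1}$ with~$f\in\Z[x]$ and~$c\in\Z$. This is the claim.
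\end{proof}

\subsection{An integrality theorem}
We now show that~$w$ has no secondary invariant.

\begin{Proposition}\label{NoErrorProp}
For every framing~$\phy$ of~$\sigma^*w$, we have~$q(w,\phy;\sigma)\in a_k\Z$.
\end{Proposition}

\begin{proof}
Since~$\widetilde{KO}(S^n)=0$, framings over~$\sigma$ always exist. Modulo~$a_k\Z$, the number does not depend on the framing. So we may treat~$w^+$ and~$w^-$ separately, and we may subtract representations of~$G$.

The class~$w^+$ is a $G$-bundle on~$S_1$, so it descends to the quotient~$S/\pm$ by the reversal. The $n$-skeleton of~$S/\pm$ is~$\R P^{n-1}\vee\sigma(\Sigma)$. The group~$KO(\R P^{n-1})$ is generated by representations of~$G/T$. After subtracting one of these, we get a class~$\gamma$ with a framing~$\phy$ over this skeleton.

The reversal acts on~$Z$ by~$(s,v)\mapsto(-s,-v)$ and preserves the orientation. The quotient~$\bar Z=\R P^n\#\R P^n$ is spin. We deform~$\bar Z\to S/\pm$ into the $n$-skeleton. In the preimage of the skeleton, the class of~$Z$ is invariant under the reversal and has degree~$\pm2$ over~$\Sigma$. So it equals~$\pm([\sigma]+[-\sigma])$, and by symmetry,
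$$q(\gamma,\phy;Z)=\pm2\,q(\gamma,\phy;\sigma)\;.$$
The framing over~$\R P^{n-1}$ also extends to a $G$-invariant framing~$\phy'$ over~$Z$, and~$q(\gamma,\phy';Z)=0$ by Lemma~\ref{InvariantLemma}. The two framings differ by a class in~$KO^{-1}(\bar Z)$. Hence~$q(\gamma,\phy;Z)\in2a_k\Z$, as required.

Now let~$\gamma=w^--(t+t^{-1})\,f(x)$ as in Lemma~\ref{OddLemma}. Since~$8k-4>4k$, its Chern character vanishes up to and including degree~$4k$. As~$S$ is $(n-2)$-connected, there is a map~$\C P^{2k-1}\to Q$ that pulls~$L$ back to the Hopf bundle. By Lemma~\ref{QLemma}, the value of~$y$ on it is odd, and we make it~$\pm1$ by adding multiples of~$S_p$ on the top cell. The circle bundle is a $T$-sphere~$Y=S(2k\,t^2)$ with a $T$-map to~$S_2$ that has degree~$\pm1$ over~$\Sigma$.

The Thom isomorphism for the spin representation~$2k\,t^2$ shows that the part of~$KO_T(Y)$ on which~$\Z_2$ acts by~$-1$ is~$(t+t^{-1})\,\Z[x]/(x^k)$. The Chern character is injective on this group. So~$\gamma$ has an invariant framing over~$Y$, for which~$q$ vanishes by Lemma~\ref{InvariantLemma}. On the other hand, $\gamma|_{S_p}$ is trivial because it descends to~$\R P^{n-1}$. Thus~$\gamma$ has a framing~$\phy$ over the $n$-skeleton of~$S$, and $q(\gamma,\phy;\sigma)=\pm q(\gamma,\phy;Y)\in a_k\Z$.
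\end{proof}

\begin{Theorem}\label{IntegralityThm}
If~$(\Sigma,\tau)$ is a framed boundary, then~$b_k\,q(\tau)\in a_k\Z$.
\end{Theorem}

\begin{proof}
We extend~$\xi$ to~$X_\sigma$ using~$\tau$. By Proposition~\ref{ProductProp}, $\zeta$ extends as a stable $T$-map. So~$w$ extends to a class in~$KO_T(X_\sigma)$, which is given by some framing~$\phy$, and~\eqref{ChwFormula} holds on~$X_\sigma$. In degree~$4k$, the class~$\hat A(\xi)$ is the sum of~$-b_k\ch_{2k}(\xi)$ and a polynomial in lower Pontryagin classes. The latter is a multiple of~$u^{2k}$. Hence
$$q(w,\phy;\sigma)=-b_k\,q(\xi,\tau;\sigma)=-b_k\,q(\tau)$$
by Lemma~\ref{PsiLemma}, and Proposition~\ref{NoErrorProp} applies.
\end{proof}

\section{The signature defect}\label{SignSection}

For a closed framed $n$-manifold~$(Y,\phy)$, choose a compact oriented manifold~$V$ with boundary~$Y$. The {\em signature defect\/}
$$\delta(Y,\phy)=\sign(V)-\int_VL_k(V,\phy)$$
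is defined using relative Pontryagin classes, and it is independent of~$V$. It depends only on the complexification of~$\phy$. If~$\phy$ extends to~$V$, then~$\delta=\sign(V)$. A change of~$\phy$ by~$\kappa\in K^{-1}(Y)$ changes~$\delta$ by~$\pm C_k\,\langle\ch\kappa,[Y]\rangle$, where
$$C_k=2^{2k+1}\,(2^{2k-1}-1)\,b_k\;.$$
We will compute~$\delta(\Sigma,\tau)$ from a framed bordism whose points are geodesics.

\subsection{A bordism of geodesics}
The discs~$F_{p,p}(e_0)$ form a bundle over~$\Sigma$. By Farrell and Hsiang~\cite{FH}, $\pi_j\Diff_\partial(D^l)\otimes\Q=0$ if~$j\not\equiv3$ mod~$4$ and~$l$ is large. Restriction to the boundary and the splitting $\Diff(S^{l-1})\simeq O(l)\times\Diff_\partial(D^{l-1})$ then show that~$\pi_{n-1}\Diff(D^l)$ is a torsion group. Let~$d$ be the order of our disc bundle.

We construct a manifold~$B$ with a map to~$\Sigma\times\Sigma$ in three steps. As before, $r$ denotes the distance between the two components.

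First, map two copies of~$\Sigma\times[0,1]$ to~$\{p\}\times\Sigma$ and to~$\Sigma\times\{p\}$. Join their upper ends by a $1$-handle~$D\times[0,1]$, where~$D\subset T_p\Sigma$ is the ball of radius~$2r_0$. Map the handle by
\begin{equation}\label{HandleFormula}
(z,s)\mapsto\bigl(\exp_p(-sz),\exp_p((1-s)z)\bigr)\;,
\end{equation}
reparametrised in~$s$ so that the map is smooth. This is a bordism from~$\Sigma\sqcup\Sigma$ to~$\Sigma\#\Sigma$. Its upper end lies in~$\{r\ge r_0\}\simeq\Sigma$ and has degree one there.

Next, take~$d$ copies of this bordism, and join their upper ends by $1$-handles inside~$\{r\ge r_0\}$. The new upper end is the connected sum~$\Sigma'$ of~$2d$ copies of~$\Sigma$. After a homotopy in~$\{r\ge r_0\}$, it is mapped by~$(f,\exp(r_0\,\sigma\circ f))$, where~$f\colon\Sigma'\to\Sigma$ has degree~$d$.

Finally, add a collar on which~$r_0$ in this formula is replaced by a coordinate~$r$ that decreases to~$0$, and another collar on which~$r=0$.

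Thus~$B$ is a boundary connected sum of~$2d$ copies of~$\Sigma\times[0,1]$. A framing~$\tau$ of~$\Sigma$ extends to~$B$, and we have
\begin{equation}\label{SigmaprimeFormula}
\delta(\Sigma',\tau)=2d\,\delta(\Sigma,\tau)\;.
\end{equation}
On~$\{0<r<r_0\}\subset B$, there is a vector field~$\partial_r$, tangent to~$\partial B$, that moves the two points apart along the short geodesic, with speeds adding up to~$1$.

Let~$\mathcal E\to B$ be the pullback of the family of spaces of broken geodesics. Over the last collar, the disc bundle~$\{E\le e_0\}$ is trivial by the choice of~$d$. There we deform~$E$, keeping the boundary of the discs a regular level set, to a function with a single, nondegenerate critical point in each fibre over~$\Sigma'$.

On~$\mathcal E\times_B\mathcal E$, consider the {\em difference function\/}
$$\Delta(c,c')=E(c)-E(c')\;.$$
Its critical points are the pairs of fibrewise critical points of~$E$ that determine the same covector~$dE\in T^*B$. Over~$\{p\}\times\Sigma$, this covector is twice the final velocity of the geodesic, and it determines the geodesic. The same holds over~$\Sigma\times\{p\}$ with the initial velocity, up to sign. So the restriction of~$\Delta$ to the part over~$\partial B$ has no critical points with~$c\ne c'$.

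Over~$\partial B$, the fibre derivative of~$E$ is transverse to zero. By a small perturbation away from~$\partial B$ and from the long geodesics, we achieve this everywhere. We also achieve that~$\Delta\ne0$ at all critical points with~$c\ne c'$.

Choose smooth nondecreasing functions~$e_1$, $e_2$ of~$r$ that equal~$e_0$ for $r\le r_0/3$, equal~$1$ for~$r\ge2r_0/3$, and satisfy~$e_1<e_2$ in between. Define~$e_s$ for~$1\le s\le2$ by linear interpolation. By Lemma~\ref{PathLemma}, the only fibrewise critical points on~$\{E=e_s\}$ are the long geodesics over a certain radius~$r_s$, and~$r_2<r_1$.

Let~$W$ be the set of fibrewise critical points with~$E\le e_1$. This is a compact $4k$-manifold, and we round its corners. Its normal bundle in~$\mathcal E$ is the dual of the vertical tangent bundle~$T^v$. Hence~$TW$ is stably isomorphic to the pullback of~$TB$, and~$\tau$ frames and orients~$W$.

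\subsection{Duality}
The following argument adapts the duality of~\cite{FR} and~\cite{ST} to a family in which a critical point leaves the fibres.

\begin{Proposition}\label{SignProp}
The boundary of~$W$ consists of two copies of~$\Sigma'$ and~$d$ standard spheres. The signature of~$W$ is zero.
\end{Proposition}

\begin{proof}
One copy of~$\Sigma'$ consists of the minima over the end of the last collar. The other consists of the long geodesics over~$\{r=r_1\}$ in the first collar. Over each copy of~$\{p\}\times\Sigma$ and~$\Sigma\times\{p\}$, the manifold~$W$ is the ball of radius~$1-r_1$ in~$T_p\Sigma$. These balls are joined in pairs by the cylinders~$S_p\times[0,1]$ of long geodesics with~$r=r_1$, and the gluing maps are linear. This proves the first claim. In particular, $H_{2k}(W)\cong H_{2k}(W,\partial W)$. We use rational coefficients throughout.

For~$i$, $j\in\{1,2\}$, put
$$M_{ij}=\{\,(c,c')\in\mathcal E\times_B\mathcal E\mid E(c)\le e_i,\ E(c')\le e_j\,\}\;.$$
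Since~$r_1\ne r_2$, the spaces~$M_{12}$ and~$M_{21}$ are compact oriented manifolds with corners, of dimension~$4k+2l$. Their faces are $\partial_+=\{E(c)=e_i\}$, $\partial_-=\{E(c')=e_j\}$, and the part~$\partial_B$ over~$\partial B$. The swap~$(c,c')\mapsto(c',c)$ exchanges~$M_{12}$ with~$M_{21}$ and~$\partial_+$ with~$\partial_-$, and it changes the sign of~$\Delta$.

Remove from~$M_{22}$ the pairs~$(c,c)$ where~$c$ is long and~$r_2\le r\le r_1$. We claim that on the rest, there is a gradient-like vector field~$X$ for~$\Delta$, tangent to~$\partial_B$, such that for all~$s$,
\begin{equation}\label{FieldFormula}
\begin{aligned}
X\bigl(E(c)-e_s\bigr)&>0&&\text{where }E(c)=e_s\;,\\
X\bigl(E(c')-e_s\bigr)&<0&&\text{where }E(c')=e_s\;.
\end{aligned}
\end{equation}
These conditions are convex, so it suffices to find~$X$ locally. Away from the sets in~\eqref{FieldFormula}, we use a gradient field. It can be chosen tangent to~$\partial_B$ because~$\Delta|_{\partial_B}$ has no critical points off the diagonal.

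Now consider a point on one of these sets. If at least one of~$c$, $c'$ is not fibrewise critical, we take the vertical gradient. If the other one is a long geodesic, we add a small multiple of a lift of~$\pm\partial_r$. If both are fibrewise critical, we may assume by symmetry that~$c$ is long and that~$E(c')<e_0$. The first variation formula gives
$$\partial_rE(c)=-2(1-r)\qquad\text{and}\qquad|\partial_rE(c')|\le2(1-2r_0)\;,$$
up to the small perturbation. So~$X=-\partial_r$ has the required properties, and the claim is proved.

Choose a small generic~$\eps>0$. The sublevel sets of~$\Delta$ at~$-\eps$ and~$\eps$ filter the pairs~$(M_{12},\partial_-)$ and~$(M_{21},\partial_-\cup\partial_B)$ in three steps. We denote the homology of the three quotients by~$C^-$, $C^0$, $C^+$ for the first pair, and by~$\bar C^-$, $\bar C^0$, $\bar C^+$ for the second. We lower all degrees by~$l$.

In both cases, the critical set at level zero is the diagonal copy of~$W$. Its normal bundle is~$T^{v*}\oplus T^v$. The Hessian is the duality pairing, and the swap acts by~$-1$ on~$T^v$. The boundary of~$W$ lies in~$\partial_+\cup\partial_B$ in the first case and in~$\partial_-\cup\partial_B$ in the second. Near the diagonal, we can choose the gradient-like field tangent to these faces, because~$W$ meets them transversally. Morse-Bott theory gives
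$$C^0_*=H_*(W)\qquad\text{and}\qquad\bar C^0_*=H_*(W,\partial W)\;.$$
Lefschetz duality in~$M_{12}$, followed by the swap, pairs~$C^-_j$ perfectly with~$\bar C^+_{4k-j}$ and~$C^0_j$ with~$\bar C^0_{4k-j}$. By the description of the normal bundle, the second pairing is the intersection pairing of~$W$, up to a global sign. Moreover, the connecting maps $C^0_{2k}\to C^-_{2k-1}$ and~$\bar C^+_{2k+1}\to\bar C^0_{2k}$ are adjoint. If~$I\subset H_{2k}(W)$ is the kernel of the first map, then~$I^\perp$ is the image of the second.

Next, we show that~$H_{l+2k}(M_{12},\partial_-)=0$. We use the Leray spectral sequence for the compactly supported cohomology of~$M_{12}\setminus\partial_-\to B$. By Lemma~\ref{PathLemma}, the fibres have cohomology only in the degrees~$l-(n-1)$, $l$ and~$l+(n-1)$. The first of these contributes only in total degrees at most~$l+2$, and the last only in total degrees at least~$l+n-1$. In degree~$l$, we have a constant sheaf on~$B$ and one on~$\{r\ge r_1\}$. Both spaces are homotopy equivalent to wedges of $n$-spheres. As~$2<2k<n-1$, nothing contributes in degree~$l+2k$. It follows that~$I$ is the image of~$C^+_{2k+1}\to C^0_{2k}$.

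Finally, include~$M_{12}$ in~$M_{22}$, and collapse~$\partial_B$ and the set~$\{E(c')\ge e_1\}$. This gives a filtered map from the first pair to the second, which induces the natural map~$H_*(W)\to H_*(W,\partial W)$. It induces an isomorphism~$C^+\to\bar C^+$. Indeed, on~$\{\Delta\ge\eps\}$, the field~$X$ is transverse to all the intermediate faces by~\eqref{FieldFormula}, and it has no zeros on these faces or on~$\partial_B$. So the flow of~$-X$ shows that the homology does not change when we move~$\partial_+$ and~$\partial_-$, or when we divide by~$\partial_B$.

Hence~$I=I^\perp$, and the signature vanishes.
\end{proof}

\subsection{Evaluation of the signature defect}
It remains to identify the framings on the boundary of~$W$.

\begin{Theorem}\label{DefectThm}
For every framing~$\tau$ of~$\Sigma$, we have~$\delta(\Sigma,\tau)=\pm C_k\,q(\tau)$.
\end{Theorem}

\begin{proof}
The function~$E$ generates a Lagrangian immersion~$W\to T^*B$. This immersion identifies~$TW\otimes\C$ with the pullback of~$TB\otimes\C$. The identification is stably homotopic to the complexification of the isomorphism that we used to frame~$W$, cf.~\cite{Gi}. To see this, note that the graph of~$dE$ is isotopic to the zero section of~$T^*\mathcal E$, and that symplectic reduction to~$T^*B$ splits off the summand~$T^v\otimes\C$. Where~$W\to B$ is a local diffeomorphism, the identification is canonically homotopic to the complexified differential of this map.

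Hence both copies of~$\Sigma'$ in~$\partial W$ carry the complexified framing~$\tau$. They have the same orientation, because the indices~$0$ and~$n-1$ are both even. Let~$\hat S$ be one of the~$d$ standard spheres in~$\partial W$. By Proposition~\ref{SignProp} and~\eqref{SigmaprimeFormula},
\begin{equation}\label{ShatFormula}
\delta(\hat S)=\pm\frac2d\,\delta(\Sigma',\tau)=\pm4\,\delta(\Sigma,\tau)\;.
\end{equation}

We regard~$\hat S$ as the boundary of~$D^n\times[0,1]$. Let~$\kappa\in K^{-1}(\hat S)$ compare its framing with the standard one. On each of the two balls, the Lagrangian immersion is the time-one map of the geodesic flow on~$T\Sigma\cong T^*\Sigma$, restricted to~$T_p\Sigma$ and rescaled. So at the point~$sv$ with~$v\in S_p$, the map~$\kappa$ is given by the linearised flow~$\Psi(s,v)$, up to shears and positive rescalings. The two balls contribute with the same sign, because they lie over equally oriented boundary components of~$B$ and the index at their centres is zero.

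We add and subtract the shells~$1-r_1\le s\le1$. Since~$\Psi(1,v)=\id$, we obtain
$$\langle\ch\kappa,[\hat S]\rangle=\pm2\ch\Psi+\langle\ch\kappa',[S^n]\rangle\;,$$
where~$\kappa'$ is defined on the sphere that is glued from the two shells and the cylinder, with the ends~$s=1$ collapsed. On the shells, the flow for time~$s$ is the flow for time~$s-1$. So~$\kappa'$ is constructed from the short geodesics in~\eqref{HandleFormula} and from the framing near~$p$ only.

We deform the metric near~$p$ to the flat metric by rescaling, and we deform the framing to a constant one. Up to matrices that are constant in the direction of~$S_p$, the map~$\kappa'$ then becomes equivariant under~$O(T_p\Sigma)$, which acts on matrices by conjugation. A reflection reverses the orientation of the sphere, whereas conjugation acts trivially on~$K^{-1}$. Hence~$\kappa'=0$.

By Lemma~\ref{PsiLemma}, $\delta(\hat S)=\pm2C_k\ch\Psi=\pm4C_k\,q(\tau)$. The theorem follows from~\eqref{ShatFormula}.
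\end{proof}

\begin{Theorem}\label{MainTheorem}
Let~$k\ge2$, and let~$\Sigma\in bP_{4k}$. If~$\Sigma$ carries a Riemannian metric all of whose geodesics are closed, then~$\Sigma$ is diffeomorphic to~$S^{4k-1}$.
\end{Theorem}

\begin{proof}
Let~$\Sigma=\partial V$ with~$V$ parallelisable, and let~$\tau$ be the induced framing. By~\cite{KM} and the Adams conjecture~\cite{Qu}, $\Sigma$ is standard if and only if~$\frac18\sign(V)$ is divisible by
$$|bP_{4k}|=a_k\,2^{2k-2}\,(2^{2k-1}-1)\,|\num(b_k)|\;,$$
where~$\num(b_k)$ is the numerator of~$b_k$, an odd integer. By Theorem~\ref{DefectThm},
$$\tfrac18\sign(V)=\tfrac18\,\delta(\Sigma,\tau)=\pm2^{2k-2}\,(2^{2k-1}-1)\,b_k\,q(\tau)\;.$$
By Theorem~\ref{IntegralityThm}, $b_k\,q(\tau)$ is an integer divisible by~$a_k$. It is also divisible by~$\num(b_k)$, because~$2q(\tau)\in\Z$ by Lemma~\ref{PsiLemma}.
\end{proof}

\begin{Corollary}\label{MainCor}
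Let~$M$ be a closed simply connected Riemannian manifold of dimension~$7$ or~$11$ all of whose geodesics are closed. Then~$M$ is diffeomorphic to the standard sphere.
\end{Corollary}

\begin{proof}
As recalled in the introduction, $M$ has the integral cohomology of a sphere, so it is a homotopy sphere. In dimensions~$7$ and~$11$, every homotopy sphere bounds a parallelisable manifold~\cite{KM}.
\end{proof}

\end{document}
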